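\documentclass[12pt]{amsart}
\usepackage{amssymb}

\begin{document}

\title[Weak type $(1,1)$ constants for cubes]{For cubes, the best weak type $(1,1)$ constants grow at least like $\sqrt d$ and at most like $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Denote by $c_d$ the optimal weak type $(1,1)$ constant of the centered maximal operator over cubes in $\mathbb{R}^d$. We prove that $\sqrt d/30\le c_d\le Cd$, with $C$ absolute. The best previous estimates were of order $d^{1/4}$ from below (Iakovlev and Str\"omberg) and of order $d\log d$ from above (Stein and Str\"omberg).
\end{abstract}

\maketitle

\section{Introduction and result.}

Write $Q(x,r):=x+[-r,r]^d$, and for $f\in L^1(\mathbb{R}^d)$ put
\begin{equation*}
A_rf(x):=\frac{1}{|Q(x,r)|}\int_{Q(x,r)}f(y)\,dy,\qquad M_df(x):=\sup_{r>0}A_r|f|(x).
\end{equation*}
We study the smallest number $c_d$ such that
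\begin{equation}\label{weak}
\alpha\,|\{M_df\ge\alpha\}|\le c_d\|f\|_1
\end{equation}
holds for every $f\in L^1(\mathbb{R}^d)$ and every $\alpha>0$.

\vskip .3 cm

\noindent{\bf Theorem.} {\em There is an absolute constant $C$ such that in every dimension $d\ge1$,
\begin{equation*}
\frac{\sqrt d}{30}\le c_d\le Cd.
\end{equation*}}

Both inequalities improve on the known orders of growth. They do not match, and we have not been able to determine the true order of $c_d$. The gap is already present when the radii are confined to one interval $[r,2r]$: our lower bound uses only such radii, and for them we know no upper bound better than $O(d)$.

E. M. Stein and J. O. Str\"omberg \cite{StSt} obtained the bound $O(d\log d)$ for the balls of an arbitrary norm, and asked whether the dependence on $d$ is necessary. J. M. Aldaz \cite{Al} proved that for cubes it is, since $c_d\to\infty$. G. Aubrun \cite{Au} then showed that $c_d\ge c(\varepsilon)(\log d)^{1-\varepsilon}$, and A. S. Iakovlev and J. O. Str\"omberg \cite{IS} that $c_d\ge cd^{1/4}$; see \cite{DGM} for an exposition. In contrast, J. Bourgain \cite{Bo} proved that the $L^p$ norm of $M_d$ stays bounded in $d$ for each $p>1$.

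As far as we know, the upper bound $O(d\log d)$ had not been lowered for cubes. A. Naor and T. Tao \cite{NT} extended it to a wide class of metric measure spaces and showed that it is sharp in that class, so removing the logarithm requires some special geometry. For euclidean balls much more is known. The bound $O(d)$ of \cite{StSt} was improved to $O(\sqrt d\log d)$ in the preprint \cite{SpSt}, and to $O(\log\log d)$ in the preprint \cite{W}. Those results rest on comparisons with the heat semigroup.

Let us indicate what we borrow. Testing (\ref{weak}) on a large piece of a lattice of Dirac deltas goes back to M. T. Men\'arguez and F. Soria \cite{MS}. Adding up the contributions of many radii at one common level, each estimated by a binomial count, is the strategy of \cite{Al}, refined in \cite{Au} and \cite{IS}. All these papers use $\mathbb{Z}^d$. Our new ingredient is a rectangular lattice with unequal periods, chosen so that the same level is the most favorable one for a whole interval of radii.

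For the upper bound, the special geometry is that a cube is tiled by $k^d$ cubes $k$ times smaller. We combine this with a convex function that is quadratic below a fixed level and linear above it, a standard device in weak type estimates for martingale square functions. Quadratic estimates in the logarithm of the scale are also central in \cite{SpSt}, where they come from an obstacle problem. Claim 6 below is a known special case of E. Lindenstrauss's maximal inequality \cite{Li} (see also \cite{NT}). We include its proof, so the paper is self-contained.

\section{Proof of the lower bound.}

Testing (\ref{weak}) on the indicator function of a cube gives $c_d\ge1$, so we may suppose that $d\ge900$.

We shall place a unit mass at each point of $p_1\mathbb{Z}\times\dots\times p_d\mathbb{Z}$, where $1\le p_i\le4/e$, and use only cubes with sidelengths
\begin{equation*}
w_k:=2^{k/d},\qquad 0\le k\le d/4.
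\end{equation*}
Note that $1\le w_k<4/e<2$. A cube of sidelength $w_k$ has volume $2^k$, and its projection on the $i$-th axis contains $0$, $1$ or $2$ points of $p_i\mathbb{Z}$. If $k$ of the projections contain two points and the others contain one, then the average over the cube is exactly $1$.

The periods will be random. Their law is designed so that this event is governed by a binomial distribution whose mean is exactly $k$, for all $k$ simultaneously. Each $k$ then contributes about $k^{-1/2}$ to the level set, and these contributions add up to about $\sqrt d$. The coordinates with $p_i>w_k$ serve to make them disjoint.

Let $p$ be a random variable with values in $[1,4/e]$ and distribution function
\begin{equation}\label{law}
\mathbb{P}(p\le w)=\frac{1+\log w}{\log4},\qquad 1\le w\le4/e.
\end{equation}
In particular, $p=1$ with probability $1/\log 4$. For $t\in[-p/2,p/2)$, let $n_p(t,w)$ be the number of points of $p\mathbb{Z}$ in $[t-w/2,t+w/2]$. For $1\le k\le d/4$, define the following subsets of $[-p/2,p/2)$:
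\begin{gather*}
I_k^2(p):=\{t:n_p(t,w_k)=2\},\qquad I_k^1(p):=\{t:n_p(t,w_k)=1\},\\
J_k(p):=\{t\in I_k^1(p):n_p(t,w_{k-1})=0\}.
\end{gather*}

\vskip .2 cm

{\em Claim 1: Let $1\le k\le d/4$ and $q:=k/d$. Then
\begin{equation*}
\mathbb{E}|I_k^2(p)|=\frac{q\,w_k}{2},\qquad \mathbb{E}|I_k^1(p)|=(1-q)w_k,\qquad \mathbb{E}|J_k(p)|\ge\frac{w_k}{d}\log\frac{10}{9}.
\end{equation*}}

{\em Proof.} Let $1\le w\le4/e$. The two points of $p\mathbb{Z}$ nearest to $t$ lie at distances $|t|$ and $p-|t|$. All others lie at distance at least $p>w/2$. Hence $n_p(t,w)=2$ precisely when $|t|\ge p-w/2$, which happens on a set of length $(w-p)_+$. Also, $n_p(t,w)\ge1$ on a set of length $\min(w,p)=w-(w-p)_+$. So $n_p(t,w)=1$ on a set of length $w-2(w-p)_+$. By (\ref{law}),
\begin{equation*}
\mathbb{E}(w-p)_+=\int_1^w\mathbb{P}(p\le s)\,ds=\frac{w\log w}{\log4}.
\end{equation*}
For $w=w_k$ this equals $qw_k/2$, and the two identities follow.

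If $p>w_k$, then $J_k(p)=\{t:w_{k-1}/2<|t|\le w_k/2\}$, a set of length $w_k(1-2^{-1/d})$. Moreover,
\begin{gather*}
\mathbb{P}(p>w_k)=1-\frac1{\log4}-\frac q2\ge0.153,\\
d(1-2^{-1/d})\ge\log2-\frac{(\log2)^2}{2d}\ge0.69.
\end{gather*}
Since $0.153\cdot0.69>0.1055>\log(10/9)$, the last assertion holds.
\qed

\vskip .2 cm

Now let $p_1,\dots,p_d$ be independent copies of $p$. Let $\mu$ be the counting measure on $\Lambda:=p_1\mathbb{Z}\times\dots\times p_d\mathbb{Z}$, and let $\Pi:=\prod_{i=1}^d[-p_i/2,p_i/2)$ be the fundamental cell. For $1\le k\le d/4$, let $E_k$ be the set of $x\in\Pi$ such that
\begin{itemize}
\item[(i)] $x_i\in I_k^2(p_i)$ for exactly $k$ indices $i$, and $x_i\in I_k^1(p_i)$ for the remaining $d-k$;
\item[(ii)] $x_i\in J_k(p_i)$ for at least one index $i$.
\end{itemize}

\vskip .2 cm

{\em Claim 2: For every choice of the periods, the sets $E_k$ are pairwise disjoint, and $\mu Q(x,w_k/2)=w_k^d$ whenever $x\in E_k$.}

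\vskip .2 cm

{\em Proof.} We have $\mu Q(x,w/2)=\prod_in_{p_i}(x_i,w)$. For $x\in E_k$, condition (i) gives $\mu Q(x,w_k/2)=2^k=w_k^d$, while (ii) gives $\mu Q(x,w_{k-1}/2)=0$. Thus $k$ is the first index for which $Q(x,w_k/2)$ meets $\Lambda$, so it is determined by $x$.
\qed

\vskip .2 cm

{\em Claim 3: For $1\le k\le d/4$ we have $\mathbb{E}|E_k|\ge\dfrac{1}{10e\sqrt k}$.}

\vskip .2 cm

{\em Proof.} Call $a$, $b$, $c$ the three expectations in Claim 1, in the order given there. Partition $E_k$ according to the set $K$ of indices for which $x_i\in I^2_k(p_i)$. The piece corresponding to $K$ has measure
\begin{equation*}
\prod_{i\in K}|I_k^2(p_i)|\left(\prod_{i\notin K}|I_k^1(p_i)|-\prod_{i\notin K}\bigl(|I_k^1(p_i)|-|J_k(p_i)|\bigr)\right).
\end{equation*}
By independence,
\begin{equation*}
\mathbb{E}|E_k|=\binom dka^kb^{d-k}\left(1-(1-c/b)^{d-k}\right).
\end{equation*}
Claim 1 and the identity $w_k^d=2^k$ give $a^kb^{d-k}=q^k(1-q)^{d-k}$, as well as
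\begin{equation*}
(1-c/b)^{d-k}\le e^{-(d-k)c/b}=e^{-dc/w_k}\le9/10.
\end{equation*}
Finally, put $s_n:=n^ne^{-n}/n!$ for $n\ge1$. This sequence decreases, because $s_{n+1}/s_n=(1+1/n)^n/e$. By Stirling's inequality $n!\le e\,n^{n+1/2}e^{-n}$, we have $s_n\ge1/(e\sqrt n)$. Therefore
\begin{equation*}
\binom dkq^k(1-q)^{d-k}=\frac{s_ks_{d-k}}{s_d}\ge s_k\ge\frac1{e\sqrt k},
\end{equation*}
and the claim follows.
\qed

\vskip .2 cm

{\em Completing the argument.} Let $E:=\bigcup_{1\le k\le d/4}E_k$. By Claims 2 and 3, and since $\sqrt d\ge30$,
\begin{equation*}
\mathbb{E}|E|\ge\frac1{10e}\sum_{1\le k\le d/4}\frac1{\sqrt k}\ge\frac{\sqrt d-2}{10e}\ge\frac{\sqrt d}{30}.
\end{equation*}
Fix periods for which $|E|\ge\sqrt d/30$. For an integer $R\ge1$, let $\Lambda_R$ consist of the points $(m_1p_1,\dots,m_dp_d)\in\Lambda$ with $\max_i|m_i|\le R$. Given $\varepsilon>0$, set
\begin{equation*}
f:=\sum_{z\in\Lambda_{R+1}}\frac{\chi_{Q(z,\varepsilon)}}{|Q(z,\varepsilon)|},\qquad\text{so that}\qquad\|f\|_1=(2R+3)^d.
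\end{equation*}
If $x\in E_k+\Lambda_R$, then $Q(x,w_k/2)$ contains $w_k^d$ lattice points, and they all belong to $\Lambda_{R+1}$. Hence
\begin{equation*}
M_df(x)\ge A_{w_k/2+\varepsilon}f(x)\ge\frac{w_k^d}{(w_k+2\varepsilon)^d}\ge(1+2\varepsilon)^{-d}.
\end{equation*}
The set $E+\Lambda_R$ has measure $(2R+1)^d|E|$, so (\ref{weak}) yields
\begin{equation*}
c_d\ge(1+2\varepsilon)^{-d}\left(\frac{2R+1}{2R+3}\right)^d\frac{\sqrt d}{30}.
\end{equation*}
It remains to let $\varepsilon\to0$ and $R\to\infty$.
\qed

\section{Proof of the upper bound.}

Now $d\ge1$ is arbitrary. Fix a nonnegative $f\in L^1(\mathbb{R}^d)$. By homogeneity, it suffices to show that $|\{M_df\ge3\}|$ is at most an absolute constant times $d\|f\|_1$. We truncate the averages and use the logarithm of the radius as parameter:
\begin{equation*}
v_t(x):=\min\{A_{e^t}f(x),1\},\qquad t\in\mathbb{R}.
\end{equation*}
This function is jointly continuous in $(t,x)$, and $v_t\in L^1\cap L^\infty$ for each $t$.

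If $M_df(x)\ge3$, then $v_t(x)=1$ on a $t$-interval of length $1/d$. We first show that multiplying the radius by an odd integer changes $v$ little in $L^2$, with a bound free of $d$. Next we use many odd integers to spread the short interval over a set of $t$'s whose measure is bounded below. This works for all $x$ outside a set of measure $O(d\|f\|_1)$. Finally, the points $x$ with so many large averages are controlled by a very lacunary maximal function.

For odd $k\ge1$ define
\begin{equation*}
S_k(x):=\left(\int_{\mathbb{R}}|v_{t+\log k}(x)-v_t(x)|^2\,dt\right)^{1/2}.
\end{equation*}

\vskip .2 cm

{\em Claim 4: For every odd $k\ge1$ we have $\|S_k\|_2^2\le8(\log k)\|f\|_1$.}

\vskip .2 cm

{\em Proof.} Put $T(s):=\min\{s,1\}$ and $\Phi(s):=2\int_0^sT$ for $s\ge0$. Since $0\le T'\le1$ almost everywhere, for all $a,b\ge0$ we have
\begin{equation}\label{convex}
\Phi(a)-\Phi(b)-\Phi'(b)(a-b)=2\int_b^a(T(s)-T(b))\,ds\ge(T(a)-T(b))^2.
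\end{equation}
Set $G(t):=\int\Phi(A_{e^t}f)\,dx$. Then $0\le G(t)\le2\|f\|_1$.

Fix $t$, and write $r:=e^t$, $u:=v_t$ and $\tilde u:=v_{t+\log k}$. Let $Pg(x)$ be the average of $g(x+2rm)$ over the $k^d$ vectors $m\in\mathbb{Z}^d$ with $\max_i|m_i|\le(k-1)/2$. The cubes $Q(x+2rm,r)$ tile $Q(x,kr)$, so $PA_rf=A_{kr}f$. Apply (\ref{convex}) with $a=A_rf(x+2rm)$ and $b=A_{kr}f(x)$, and average over $m$. The linear term vanishes, leaving
\begin{equation*}
P\Phi(A_rf)-\Phi(A_{kr}f)\ge P(u^2)-(Pu)^2+(Pu-\tilde u)^2.
\end{equation*}
Integration in $x$ gives
\begin{equation}\label{gap}
G(t)-G(t+\log k)\ge\|u\|_2^2-\|Pu\|_2^2+\|Pu-\tilde u\|_2^2.
\end{equation}

The Fourier multiplier of $P$ is $h(\xi)=\prod_iD(r\xi_i)$, where
\begin{equation*}
D(\theta):=\frac1k\sum_{|j|\le(k-1)/2}e^{2ij\theta}=\frac{\sin k\theta}{k\sin\theta}.
\end{equation*}
The function $D$ is even and $\pi$-periodic, and $|D|\le1$. If $\theta\in[0,\pi/2]$ and $D(\theta)<0$, then $\theta>\pi/k$, so $k\sin\theta\ge2k\theta/\pi>2$. Thus $D$ takes values in $[-1/2,1]$, and so does $h$. On this interval $(1-h)^2\le3(1-h^2)$. By Plancherel's theorem,
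\begin{equation*}
\|u-Pu\|_2^2\le3\left(\|u\|_2^2-\|Pu\|_2^2\right).
\end{equation*}
Combining this with (\ref{gap}) and the Cauchy--Schwarz inequality, we get
\begin{equation*}
\|u-\tilde u\|_2^2\le4\left(\tfrac13\|u-Pu\|_2^2+\|Pu-\tilde u\|_2^2\right)\le4\bigl(G(t)-G(t+\log k)\bigr).
\end{equation*}
Now integrate in $t$. For every $L>0$,
\begin{equation*}
\int_{-L}^L\bigl(G(t)-G(t+\log k)\bigr)dt=\int_{-L}^{-L+\log k}G-\int_L^{L+\log k}G\le2(\log k)\|f\|_1,
\end{equation*}
and the claim follows by letting $L\to\infty$.
\qed

\vskip .2 cm

Let $N$ be the least nonnegative integer with $3^N\ge d$, so that $3^N<3d$. For $0\le n\le N$, let $K_n$ be the set of odd integers in $[3^n,3^{n+1})$. It has $3^n$ elements, and $K_0=\{1\}$. Define probability densities on $\mathbb{R}$, and the corresponding averages of $v$, by
\begin{equation*}
\rho_n:=\frac d{3^n}\sum_{k\in K_n}\chi_{[\log k,\,\log k+1/d]},\qquad V_n(x,s):=\int v_{s+t}(x)\rho_n(t)\,dt.
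\end{equation*}
The logarithms of consecutive elements of $K_n$ are at least $2\cdot3^{-n-1}$ apart. So an interval of length $1/d$ contains at most $1+3^{n+1}/(2d)$ of them, and
\begin{equation}\label{rho}
\|\rho_n\|_2^2\le\|\rho_n\|_\infty\le\frac d{3^n}+\frac32\le\frac{6d}{3^n}\qquad(0\le n\le N).
\end{equation}
In particular $\rho_N\le5/2$. Observe also that $\rho_N$ is supported in an interval of length less than $3$.

\vskip .2 cm

{\em Claim 5: There is a function $B\ge0$ such that $|V_N(x,s)-V_0(x,s)|\le B(x)$ for all $x$ and $s$, and $\|B\|_2^2\le C_1d\|f\|_1$, where $C_1$ is absolute.}

\vskip .2 cm

{\em Proof.} Let $0\le n<N$. We compare both $V_n$ and $V_{n+1}$ with the average taken over products $kl$, where $k\in K_n$ and $l\in K_{n+1}$. This average can be written in two ways:
\begin{equation}\label{twoways}
\frac1{3^{n+1}}\sum_{l\in K_{n+1}}V_n(x,s+\log l)=\frac1{3^n}\sum_{k\in K_n}V_{n+1}(x,s+\log k).
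\end{equation}
Indeed, each side equals $3^{-2n-1}\sum_{k,l}V_0(x,s+\log k+\log l)$. By the Cauchy--Schwarz inequality,
\begin{equation*}
|V_j(x,s+\log k)-V_j(x,s)|\le\|\rho_j\|_2\,S_k(x)
\end{equation*}
for every $j$ and every odd $k$. Using this on both sides of (\ref{twoways}), together with (\ref{rho}), we find that $|V_{n+1}(x,s)-V_n(x,s)|$ is at most
\begin{equation*}
B_n(x):=\sqrt{\frac{6d}{3^n}}\left(\frac1{3^{n+1}}\sum_{l\in K_{n+1}}S_l(x)+\frac1{3^n}\sum_{k\in K_n}S_k(x)\right),
\end{equation*}
which does not depend on $s$. By Claim 4, $\|S_k\|_2^2\le9(n+2)\|f\|_1$ for every $k\in K_n\cup K_{n+1}$. Hence
\begin{equation*}
\|B_n\|_2\le6\sqrt{6(n+2)3^{-n}}\,\sqrt{d\|f\|_1}.
\end{equation*}
The series $\sum_n\sqrt{(n+2)3^{-n}}$ converges, so $B:=\sum_{0\le n<N}B_n$ has the required properties.
\qed

\vskip .2 cm

{\em Claim 6: Let $(r_j)_{j\in\mathbb{Z}}$ be positive numbers with $r_{j+1}\le r_j/d$ for all $j$. Then $\alpha\,|\{\sup_jA_{r_j}f>\alpha\}|\le8\|f\|_1$ for every $\alpha>0$.}

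\vskip .2 cm

{\em Proof.} By monotone convergence, it is enough to consider finitely many radii, say $r_1,\dots,r_J$. Put $H_j:=\{A_{r_j}f>\alpha\}$, a set of finite measure, and $\tilde A_j:=eA_{(1+1/d)r_j}$. Since $(1+1/d)^d\le e$, for $g\ge0$ we have
\begin{equation}\label{enlarge}
A_{r_j}g(y)\le\tilde A_jg(x)\qquad\text{whenever }\|x-y\|_\infty\le r_j/d.
\end{equation}
Define successively
\begin{equation*}
F_j:=\Bigl\{x\in H_j:\sum_{i<j}\tilde A_i\chi_{F_i}(x)\le1\Bigr\}.
\end{equation*}
A point of $\bigcup_jH_j$ either belongs to some $F_j$ or satisfies $\sum_i\tilde A_i\chi_{F_i}>1$. By Chebyshev's inequality,
\begin{equation*}
\Bigl|\bigcup_jH_j\Bigr|\le(1+e)\sum_j|F_j|.
\end{equation*}

Next we check that $\sum_iA_{r_i}\chi_{F_i}(y)\le2$ for every $y$. If the sum is not zero, let $j$ be the largest index such that $Q(y,r_j)$ meets $F_j$, and pick $x\in Q(y,r_j)\cap F_j$. The terms with $i>j$ vanish, and the $j$-th term is at most $1$. For $i<j$ we have $\|x-y\|_\infty\le r_j\le r_i/d$. By (\ref{enlarge}) and the definition of $F_j$, these terms add up to at most $1$. Consequently,
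\begin{equation*}
\alpha\sum_j|F_j|\le\sum_j\int_{F_j}A_{r_j}f=\int f\sum_jA_{r_j}\chi_{F_j}\le2\|f\|_1.
\end{equation*}
Since $2(1+e)<8$, the claim is proved.
\qed

\vskip .2 cm

{\em Completing the argument.} Suppose that $M_df(x)\ge3$, and choose $s$ with $A_{e^s}f(x)>e$. For $0\le t\le1/d$ we have
\begin{equation*}
A_{e^{s+t}}f(x)\ge e^{-dt}A_{e^s}f(x)>1,
\end{equation*}
so $V_0(x,s)=1$. By Claim 5, either $B(x)\ge1/2$, or $x$ belongs to the open set
\begin{equation*}
F:=\{x:V_N(x,s)>1/2\text{ for some }s\}.
\end{equation*}
The first alternative occurs on a set of measure at most $4C_1d\|f\|_1$.

To estimate $|F|$, put $\ell:=3+\log d$, and for $0\le\sigma<\ell$ let
\begin{equation*}
M^\sigma f:=\sup_{j\in\mathbb{Z}}A_{e^{\sigma-j\ell}}f.
\end{equation*}
Claim 6 applies to each $M^\sigma$. If $V_N(x,s)>1/2$, then the set $\{t:v_{s+t}(x)>1/4\}$ has probability at least $1/4$ under the density $\rho_N$. Since $\rho_N\le5/2$, this set meets the support of $\rho_N$ in a set of Lebesgue measure at least $1/10$. That support lies in an interval shorter than $\ell$, on which reduction modulo $\ell$ is injective. Thus, for every $x\in F$,
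\begin{equation*}
|\{\sigma\in[0,\ell):M^\sigma f(x)>1/4\}|\ge1/10.
\end{equation*}
By Fubini's theorem and Claim 6,
\begin{equation*}
|F|\le10\int_0^\ell|\{M^\sigma f>1/4\}|\,d\sigma\le320\,\ell\,\|f\|_1.
\end{equation*}
Altogether,
\begin{equation*}
|\{M_df\ge3\}|\le\bigl(4C_1d+320(3+\log d)\bigr)\|f\|_1\le(4C_1+960)\,d\,\|f\|_1,
\end{equation*}
so $c_d\le Cd$ with $C=3(4C_1+960)$.
\qed

\end{document}
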